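\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Sca}{\mathbb{K}}
\begin{document}
\title[Complete metric algebras without closed ideals]{Complete metric algebras without closed ideals and the failure of the Gelfand--Mazur theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Enriching classical function algebras by distance functions from sets of finite complexity, we construct an infinite-dimensional commutative unital $B_0$-algebra with no non-trivial closed ideal, and an infinite-dimensional $F$-algebra that is a field. This solves the closed ideal problem for commutative $B_0$-algebras and shows that the Gelfand--Mazur theorem fails for $F$-algebras, answering two questions of \.Zelazko.

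The field can be made to contain the Gurarij space, and thus every separable Banach space, as a closed subspace. A discrete version of the method gives an infinite abelian Polish group with no non-trivial closed subgroup.
\end{abstract}
\maketitle

\section*{Introduction}
An \emph{$F$-algebra} is an algebra over $\Sca\in\{\Rea,\Com\}$ with a complete metrizable vector topology in which multiplication is jointly continuous. A locally convex $F$-algebra is called a \emph{$B_0$-algebra}. Commutative Banach algebra theory rests on two facts. The maximal ideals of a unital algebra are closed, and, by the Gelfand--Mazur theorem, a complex Banach algebra that is a field equals $\Com$. \.Zelazko extended the second fact to $B_0$-algebras in \cite{Ze1} and to locally bounded $F$-algebras in \cite{Ze2}. He raised the following two questions (see \cite{Ze3,Ze4}), which as far as we know have remained open. Does the Gelfand--Mazur theorem hold for all $F$-algebras? Does every infinite-dimensional commutative unital $F$-algebra, or at least every such $B_0$-algebra, have a closed ideal other than $\{0\}$ and itself?

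We answer both questions in the negative. Our construction resembles the way Doucha \cite{Do} enriches the Urysohn and Gurarij spaces. He records a closed subset by its distance function, and a closed subspace by the corresponding seminorm, since such Lipschitz data extend to the completion. He then solves an extension problem approximately at finite stages, shows that approximate solvability survives completion, and, for the Urysohn space, turns approximate solutions into exact ones. Our problem is to solve the equation $kf=1$. The added structure consists of the distance functions from sets of polynomials, or rational functions, of bounded degree. We need no homogeneity, so no Fra\"iss\'e limit is formed. On the other hand, there is a new difficulty: the solution $k$ may be huge, and it amplifies the error made in approximating $f$. We overcome this by rescaling each distance function after the solutions of the corresponding stage have been chosen.

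The closest earlier examples known to us each lack one of the required properties. Williamson \cite{Wi} made the field $\Com(t)$ into a metrizable topological algebra, for instance by convergence in measure, but not into a complete one. Waelbroeck (see \cite{Wa}) found a complete topological field properly containing $\Com$, and Atzmon (see \cite{At1,At2}) a complete commutative locally convex algebra without non-trivial closed ideals. Neither is metrizable.

Some of our tools are classical. We work inside the algebra $L^\omega$ of Arens \cite{Ar} and, like Williamson, inside $L_0$. That very good approximation by polynomials or rational functions forces quasi-analyticity goes back to Bernstein and to Gonchar \cite{Go}. The splitting of a vector into a head, treated by compactness, and a tail that the multipliers do not enlarge, is familiar from Read's work \cite{Re} on invariant subspaces.

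Here is a summary of the results. Both theorems hold over $\Rea$ and over $\Com$.
\begin{thm}
The algebra of polynomials in one variable has a completion $X$ such that
\begin{itemize}
\item $X$ is a $B_0$-algebra whose only closed ideals are $\{0\}$ and $X$,
\item multiplication by the variable has no non-trivial closed invariant subspace in $X$.
\end{itemize}
\end{thm}
\begin{thm}
There is a separable $F$-algebra that
\begin{itemize}
\item is a field,
\item contains an isomorphic copy of every separable Banach space as a closed linear subspace.
\end{itemize}
\end{thm}
A counterpart of the first theorem for the group $\Int$ is proved at the end of Section \ref{secB}.

\section{Preliminaries}
All algebras are commutative and unital. For background on topological algebras we refer to \cite{Ze3,Wa}. An \emph{$F$-seminorm} on a vector space is a non-negative subadditive function $q$ such that $q(\lambda f)\leq q(f)$ for $|\lambda|\leq 1$, and $q(\lambda f)\to 0$ as $\lambda\to 0$.

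\begin{defin}
An \emph{ambient algebra} is a separable $F$-algebra $A$ whose topology is given by $F$-seminorms $q_1\leq q_2\leq\ldots$ satisfying
\begin{equation}\label{amb}
q_j(fg)\leq q_{j+1}(f)+q_{j+1}(g).
\end{equation}
\end{defin}
We need two examples.
\begin{itemize}
\item The Arens algebra $L^\omega=\bigcap_{p<\infty}L_p[0,1]$, with $q_j(f)=\min\{1,\|f\|_{2^j}\}$. Here \eqref{amb} follows from the Cauchy--Schwarz inequality.
\item The algebra $L_0$ of measurable functions on a standard probability space $(\Omega,P)$. Every $q_j$ is equal to
$$\|f\|_0=\inf\{\varepsilon>0:P(|f|>\varepsilon)\leq\varepsilon\},$$
which defines convergence in measure. Here \eqref{amb} holds because $\alpha\beta\leq\alpha+\beta$ for $\alpha,\beta\in[0,1]$.
\end{itemize}

\begin{defin}
A \emph{scale} in an ambient algebra $A$ consists of
\begin{itemize}
\item an increasing family $(K_m)_{m\in\Int}$ of subsets of $A$, each closed under multiplication by scalars, such that $K_m=\{0\}$ for $m<0$, $1\in K_0$, and $r+s,\ rs\in K_{m+1}$ whenever $r,s\in K_m$,
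\item integers $0=a_0<a_1<\ldots$,
\item reals $1=M_0\leq M_1\leq\ldots$ tending to infinity.
\end{itemize}
For $n\geq 0$, $j\geq 1$ and $f\in A$ we define the rescaled distance functions
$$\delta_{n,j}(f)=\inf\{q_j(M_n^j(f-r)):r\in K_{a_n-j}\},\qquad p_j(f)=\sup_{n\geq 0}\delta_{n,j}(f).$$
The \emph{enriched algebra} of the scale is
$$X=\{f\in A:\lim_{n\to\infty}\delta_{n,j}(f)=0\text{ for every }j\}.$$
We also write $K=\bigcup_mK_m$ and $U_j=\{f\in X:p_j(f)<2^{-j}\}$.
\end{defin}
Note that $\delta_{0,j}=q_j$, so $q_j\leq p_j$. The next lemma identifies $X$ with the completion of $K$ with respect to the added structure.

\begin{lem}\label{enrich}
The set $X$ is a subalgebra of $A$. With the sets $U_j$ as a base of neighbourhoods of zero, it is a separable $F$-algebra. The inclusion $X\subseteq A$ is continuous, and $K$ is a dense subalgebra of $X$.
\end{lem}
\begin{proof}
The definition gives $\delta_{n,j}\leq\delta_{n,j+1}$, $\delta_{n,j}(\lambda f)\leq\delta_{n,j}(f)$ for $|\lambda|\leq1$, and
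\begin{equation}\label{sum}
\delta_{n,j}(f+g)\leq\delta_{n,j+1}(f)+\delta_{n,j+1}(g).
\end{equation}
So $X$ is a linear subspace containing $K$, each $U_j$ is balanced, and $U_{j+1}+U_{j+1}\subseteq U_j$.

Each $U_j$ is absorbing. Indeed, for $f\in X$ choose $N$ with $\delta_{n,j}(f)<2^{-j-1}$ for all $n>N$. The same bound holds for $\lambda f$ if $|\lambda|\leq1$. For $n\leq N$ we have $\delta_{n,j}(\lambda f)\leq q_j(\lambda M_N^jf)$, which tends to $0$ with $\lambda$. Thus the sets $U_j$ define a metrizable vector topology finer than that of $A$. In it, $f_k\to0$ if and only if $p_j(f_k)\to0$ for every $j$.

\emph{Multiplication.} Let $r,s\in K_{a_n-j-1}$, so that $rs\in K_{a_n-j}$. Put $u=M_n^{j+1}(f-r)$ and $v=M_n^{j+1}(g-s)$. Then
$$M_n^j(fg-rs)=u\cdot\frac{g}{M_n}+v\cdot\frac{f}{M_n}-M_n^{-j-2}uv.$$
By \eqref{amb},
$$\delta_{n,j}(fg)\leq 2\delta_{n,j+1}(f)+2\delta_{n,j+1}(g)+q_{j+1}(f/M_n)+q_{j+1}(g/M_n).$$
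Since $M_n\to\infty$, it follows that $X$ is a subalgebra. It also follows that $p_j(fg)\leq3p_{j+1}(f)+3p_{j+1}(g)$. So multiplication is continuous at $(0,0)$ and, being bilinear, everywhere.

\emph{Completeness.} A Cauchy sequence $(f_k)$ in $X$ has a limit $f$ in $A$. Each $\delta_{n,j}$ is continuous on $A$, because it is a distance function for a continuous pseudometric. Hence, for every $j$,
$$p_j(f-f_k)\leq\sup_{l\geq k}p_j(f_l-f_k)\to0\qquad(k\to\infty).$$
By \eqref{sum}, $\limsup_n\delta_{n,j}(f)\leq p_{j+1}(f-f_k)$ for every $k$. So $f\in X$, and $f_k\to f$ in $X$.

\emph{Density of $K$.} Fix $f\in X$ and $j$. Choose $r_N\in K_{a_N-j-1}$ so that $\varepsilon_N=q_{j+1}(M_N^{j+1}(f-r_N))$ tends to $0$. For $n\leq N$, taking $r=0$ in the definition gives $\delta_{n,j}(f-r_N)\leq\varepsilon_N$. For $n>N$ we have $\delta_{n,j+1}(-r_N)=0$, so \eqref{sum} gives $\delta_{n,j}(f-r_N)\leq\delta_{n,j+1}(f)$. Therefore $p_j(f-r_N)\to0$.

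\emph{Separability.} Differences of elements of $K_m$ lie in $K_{m+1}$. For fixed $j$, all but finitely many of the functions $\delta_{n,j}$ vanish on $K_{m+1}$, and the others are continuous on $A$. So $X$ and $A$ induce the same topology on $K_m$. Hence each $K_m$ is separable in $X$, and so is $X$ itself.
\end{proof}

\section{The closed ideal problem}\label{secB}
This section treats the locally convex case. As in the next one, we give a short statement first and describe the object more exactly in a remark.
\begin{thm}\label{thmB}
There exists an infinite-dimensional separable $B_0$-algebra $X$ whose only closed ideals are $\{0\}$ and $X$.
\end{thm}
\begin{remark}
We shall have $\Sca[t]\subseteq X\subseteq L^\omega$, and for every non-zero $f\in X$ the set $\{kf:k\in\Sca[t]\}$ will be dense in $X$. In particular, multiplication by $t$ has no non-trivial closed invariant subspace.
\end{remark}
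\begin{proof}
The ambient algebra is $L^\omega$. At finite stages we use the following uniform approximate division, whose proof we postpone.
\begin{claim}\label{divide}
For all $d,n\in\Nat$ and $\eta>0$ there are $d'\in\Nat$ and $C>0$ with the following property. For every polynomial $s$ of degree at most $d$ with $\|s\|_2\geq1/n$, there is a polynomial $k$ of degree at most $d'$ such that $\|k\|_\infty\leq C$ and $\|ks-1\|_{2^n}\leq\eta$.
\end{claim}
We define a scale. Put $a_n=n(n+1)/2$. For $m\geq0$, the set $K_m$ will be the space of polynomials of degree at most $d_m$. We start with $d_0=1$ and $M_0=1$.

Let $n\geq1$, and suppose that $M_{n-1}$ and all $d_m$ with $m\leq a_{n-1}$ have been chosen. Put
$$\eta_n=\frac1{nM_{n-1}^n}.$$
For $m=a_{n-1},\ldots,a_n-1$ in turn, apply Claim \ref{divide} to $d_m$, $n$ and $\eta_n$, and let $d_{m+1}=\max\{d',2d_m\}$. Then choose $M_n\geq M_{n-1}+1$ larger than the $n$ constants $C$ so obtained. This defines a scale with $K=\Sca[t]$ and with the following property.
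\begin{itemize}
\item[$(*)$] If $a_{n-1}\leq m<a_n$, $s\in K_m$ and $\|s\|_2\geq1/n$, then there is $k\in K_{m+1}$ with $\|k\|_\infty\leq M_n$ and $\|ks-1\|_{2^n}\leq\eta_n$.
\end{itemize}

Let $X$ be the enriched algebra. Every $K_m$ is a linear subspace, so every $\delta_{n,j}$ is the minimum of $1$ and a seminorm. Hence the sets $U_j$ are convex. By Lemma \ref{enrich}, $X$ is a separable $B_0$-algebra in which $\Sca[t]$ is dense. The main point is that approximate division passes from $K$ to its completion.
\begin{lem}\label{lemB}
For every non-zero $f\in X$ and every $j\geq1$ we have $\inf_{k\in K}p_j(kf-1)=0$.
\end{lem}
The lemma implies the theorem. Indeed, the closure of $Kf$ contains $1$ and is invariant under multiplication by $K$. So it contains $K$, and therefore equals $X$.

To prove Lemma \ref{lemB}, fix $f$ and $j$. Since $\delta_{l,j+2}(f)\to0$, there are $s_l\in K_{a_l-j-2}$ such that
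$$\varepsilon_l=M_l^{j+2}\|f-s_l\|_{2^{j+2}}\to0.$$
In particular $\|s_l\|_2\to\|f\|_2>0$. Let $n\geq j+2$ be so large that $\|s_n\|_2\geq1/n$. Since $a_n-j-2\geq a_{n-1}$, property $(*)$ gives $k\in K_{a_n-j-1}$ with
$$\|k\|_\infty\leq M_n,\qquad\|ks_n-1\|_{2^n}\leq\eta_n.$$
We estimate $\delta_{l,j}(kf-1)$ for every $l\geq 0$.

Suppose that $l<n$. Taking $r=0$ in the definition, we get
$$\delta_{l,j}(kf-1)\leq M_l^j\|ks_n-1\|_{2^j}+M_l^j\|k\|_\infty\|f-s_n\|_{2^j}\leq\frac1n+\varepsilon_n.$$

Suppose that $l\geq n$. Both $k$ and $s_l$ lie in $K_{a_l-j-1}$, and $K_{a_l-j}$ is a linear space containing $1$. So we may take $r=ks_l-1$, and we get
$$\delta_{l,j}(kf-1)\leq M_l^j\|k\|_\infty\|f-s_l\|_{2^j}\leq\varepsilon_l.$$

Altogether $p_j(kf-1)\leq1/n+\sup_{l\geq n}\varepsilon_l$. This tends to $0$ as $n\to\infty$, which proves the lemma.

We still owe the proof of Claim \ref{divide}. Let $S$ be the compact set of polynomials $s$ of degree at most $d$ with $\|s\|_2=1$. Each $s\in S$ has finitely many zeros. By dominated convergence,
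$$s\cdot\frac{\bar s}{|s|^2+\gamma}\to1\quad\text{in }L_{2^n}\text{ as }\gamma\to0^+.$$
By the Weierstrass theorem there is thus a polynomial $k$ with $\|ks-1\|_{2^n}<\eta$. The same $k$ works on a neighbourhood of $s$, so finitely many polynomials $k_1,\ldots,k_N$ suffice for all of $S$. Let $d'$ bound their degrees and let $C=n\max_i\|k_i\|_\infty$. For a general $s$ with $\|s\|_2\geq1/n$, one of the polynomials $k_i/\|s\|_2$ is as required.
\end{proof}

The same argument works with integers in place of polynomials. There is no ambient algebra now. Instead we prescribe a partial norm and take the greatest norm below it, as is done for vector spaces in \cite{Do}, and as goes back to Graev for groups. Topologizing $\Int$ by making a sparse sequence converge to zero is a standard technique, see \cite{PZ}. What matters here is the control over all elements of the completion.
\begin{thm}\label{thmZ}
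There is an invariant metric on $\Int$ whose completion $G$ has no closed subgroups other than $\{0\}$ and $G$.
\end{thm}
\begin{proof}
Let $b_0=1$, and choose primes $b_1<b_2<\ldots$ with
\begin{equation}\label{primes}
b_n>n+\sum_{1\leq i<n}b_i^{2^i}.
\end{equation}
Put $\nu_n(0)=0$ for all $n$. For an integer $m\neq0$, put $\nu_0(m)=1$ and
$$\nu_n(m)=2^{-n}(1+\log_{b_n}|m|)\qquad(n\geq1).$$
These functions are even and subadditive, since $|m+m'|\leq2|mm'|$ for non-zero $m,m'$. For $n\geq1$ they have two further properties:
\begin{itemize}
\item if $\nu_n(m)\leq1$, then $|mb_n|\leq b_n^{2^n}$,
\item if $1\leq k\leq b_n$, then $\nu_n(km)\leq\nu_n(m)+2^{-n}$.
\end{itemize}
Let $\|x\|$ be the infimum of the costs $\sum_n\nu_n(m_n)$ over all finite representations $x=\sum_nm_nb_n$.

This is a group norm. Indeed, consider a representation of $x\neq0$ of cost less than $1$. Then $m_0=0$. If $m_n$ is the last non-zero coefficient, then $b_n\leq|x|+\sum_{1\leq i<n}b_i^{2^i}$. So $n<|x|$ by \eqref{primes}, and the cost is at least $2^{-|x|}$.

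Let $x\neq0$ belong to the completion $G$. Write $x$ as the sum of a series of integers with summable norms, and represent these integers with finite total cost. A non-zero coefficient of $b_n$ costs at least $2^{-n}$, so there are only finitely many of them for each $n$. Regrouping, we obtain
$$x=\sum_{n\geq0}m_nb_n,\qquad\sum_{n\geq0}\nu_n(m_n)<\infty.$$
After absorbing finitely many terms into $m_0$, we may assume that $\nu_n(m_n)\leq1$ for all $n$.

Put $s_n=\sum_{i<n}m_ib_i$. For large $n$ we have $0<|s_n|<b_n$, by \eqref{primes} and because $s_n\to x\neq0$. As $b_n$ is prime, there are integers $k,m$ with $1\leq k<b_n$, $|m|\leq b_n$ and $ks_n=1+mb_n$. Then
$$\|kx-1\|\leq\nu_n(m)+\sum_{i\geq n}\nu_i(km_i)\leq2^{1-n}+\sum_{i\geq n}\bigl(\nu_i(m_i)+2^{-i}\bigr).$$
The right-hand side tends to $0$. So the closed subgroup generated by $x$ contains $1$, and it equals $G$.
\end{proof}

\section{The Gelfand--Mazur problem}
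We now make the division exact. By \cite{Ze1} this forces us to give up local convexity, so we pass from polynomials in $L^\omega$ to rational functions in $L_0$.
\begin{thm}\label{thmF}
For every separable Banach space $E$ there exists a separable $F$-algebra $F$ that is a field and contains $E$ as a closed linear subspace.
\end{thm}
\begin{remark}
That is, there is a linear homeomorphism of $E$ onto a closed subspace of $F$. If $E$ is the Gurarij space, or any other universal separable Banach space over $\Sca$, then $F$ contains every separable Banach space. For $\Sca=\Com$, every element of $F\setminus\Com$ has empty spectrum.
\end{remark}
\begin{proof}
Let $\Omega=[0,1]^\Nat$, with the product Lebesgue measure $P$ and coordinates $t_1,t_2,\ldots$. The ambient algebra is $L_0=L_0(\Omega)$. A non-zero polynomial vanishes only on a null set, so the field $K=\Sca(t_1,t_2,\ldots)$ of rational functions is a subalgebra of $L_0$. We write $\partial_i$ for differentiation with respect to $t_i$ on $K$.

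For $m\geq0$, let $K_m$ consist of the quotients $u/v$, where $u$ and $v\neq0$ are polynomials in $t_1,\ldots,t_m$ of total degree at most $2^m$. Sums and products of two elements of $K_m$ lie in $K_{m+1}$. The inverse of a non-zero element of $K_m$ lies in $K_m$. At finite stages we use the following soft inequality of Remez type.
\begin{claim}\label{remez}
For every $n\geq1$ there is $C_n\geq1$ with the following property. Let $r\in K_n$ and $\gamma>0$ satisfy $P(|r|\leq\gamma)\geq2^{-n}$. Then, outside a set of measure at most $2^{-n}$, we have $|r|\leq C_n\gamma$ and $|\partial_ir|\leq C_n\gamma$ for all $i$.
\end{claim}
Put $a_n=n$, $M_0=1$ and $M_n=\max\{M_{n-1},2^nC_n\}$. This defines a scale, and we let $X$ be its enriched algebra. Claim \ref{remez} gives, for all $n\geq1$, $r\in K_n$ and $i\geq1$,
\begin{equation}\label{small}
P(|r|\leq1/M_n)\geq2^{-n}\ \Longrightarrow\ \|r\|_0\leq2^{-n}\text{ and }\|\partial_ir\|_0\leq2^{-n}.
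\end{equation}
We need two more claims. The first one already refutes the Gelfand--Mazur theorem for $F$-algebras, and the second serves to embed $E$.
\begin{claim}\label{field}
$X$ is a field.
\end{claim}
\begin{claim}\label{deriv}
Each $\partial_i$ extends to a continuous linear map $X\to L_0$ satisfying $\partial_i(fg)=f\partial_ig+g\partial_if$.
\end{claim}

Let us first deduce the theorem. Choose functionals $e_1^*,e_2^*,\ldots$ of norm at most $1$ that separate the points of $E$, and put $\sigma_i=2^{-i}M_{2i}^{-i}$. Let $L_0(E)$ be the space of measurable $E$-valued functions on $\Omega$ with convergence in measure. It is separable, metrizable and complete, and it is a topological module over $L_0$. Hence $X\times L_0(E)$, with the product
$$(f,\Phi)(g,\Psi)=(fg,\ f\Psi+g\Phi),$$
is a separable $F$-algebra with unit $(1,0)$. Define
$$F=\{(f,\Phi)\in X\times L_0(E):\partial_if=\sigma_i\,e_i^*\circ\Phi\text{ for all }i\}.$$
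By Claim \ref{deriv}, this is a closed unital subalgebra.

Let $(f,\Phi)\in F$ be non-zero. Then $f\neq0$, since the $e_i^*$ separate points. By Claim \ref{field} we have $1/f\in X$, and the Leibniz rule gives $\partial_i(1/f)=-f^{-2}\partial_if$. So $(1/f,-f^{-2}\Phi)$ belongs to $F$, and it is the inverse of $(f,\Phi)$. Thus $F$ is a field.

For $e\in E$ let
$$Je=\sum_{i\geq1}\sigma_ie_i^*(e)\,t_i.$$
The series converges uniformly. Its part with $i\leq n-j$ belongs to $K_{n-j}$, so
$$\delta_{n,j}(Je)\leq c_{n,j}\|e\|,\qquad\text{where }c_{n,j}=M_n^j\sum_{i>\max\{n-j,0\}}\sigma_i.$$
If $n\geq2j$ and $i>n-j$, then $2i>n$ and $i>j$, so $M_n^j\sigma_i\leq2^{-i}$. Hence $c_{n,j}\to0$ as $n\to\infty$, for each $j$. It follows that $J$ is a continuous linear map from $E$ to $X$.

The same estimate applies to the remainder of the series after $N$ terms, with $c_{n,j}$ replaced by $\min\{c_{n,j},M_n^j\sum_{i>N}\sigma_i\}$. The supremum of these numbers over $n$ tends to $0$ as $N\to\infty$. So the series converges in $X$, and Claim \ref{deriv} gives $\partial_iJe=\sigma_ie_i^*(e)$.

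Therefore, viewing $e$ as a constant function, we have a continuous linear map $e\mapsto(Je,e)$ from $E$ to $F$. Constant functions converge in measure exactly when they converge in norm, so this map is a homeomorphism onto its range. The range is complete, hence closed. It remains to prove the three claims.

\medskip
\emph{Proof of Claim \ref{remez}.} Let $S$ be the compact set of polynomials in $t_1,\ldots,t_n$ of degree at most $2^n$ with supremum norm $1$ on $\Omega$. For $u\in S$ choose $c_u>0$ with $P(|u|<2c_u)<2^{-n}$. Then $P(|u'|<c_u)<2^{-n}$ whenever $\|u'-u\|_\infty<c_u$. By compactness there are $c\in(0,1)$ and $B\geq1$ such that
$$P(|u|<c)<2^{-n}\quad\text{and}\quad\|\partial_iu\|_\infty\leq B\qquad\text{for all }u\in S\text{ and all }i.$$
We may assume that $r\neq0$, and write $r=\lambda u/v$ with $u,v\in S$ and $\lambda>0$. By the hypothesis on $r$, there is a point where $|r|\leq\gamma$, $|u|\geq c$ and $v\neq0$. Hence $\lambda\leq\gamma/c$. On the set where $|v|\geq c$ we now have $|r|\leq\gamma c^{-2}$ and $|\partial_ir|\leq2B\gamma c^{-3}$. So $C_n=2Bc^{-3}$ works.

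\medskip
\emph{Proof of Claim \ref{field}.} Let $f\in X$, and suppose that $\beta=P(f=0)>0$. Choose $r_n\in K_{n-1}$ with $\|M_n(f-r_n)\|_0\to0$. For large $n$ we have
$$P(|r_n|\leq1/M_n)\geq\beta/2\geq2^{-n}.$$
By \eqref{small}, $r_n\to0$ in measure. Since also $r_n\to f$ in measure, $f=0$.

So a non-zero $f\in X$ is non-zero almost everywhere, and $1/f\in L_0$. Fix $j$, and choose $r_n\in K_{n-j}$ with $M_n^j(f-r_n)\to0$ in measure. Then $r_n\to f$ in measure. Hence $r_n\neq0$ for large $n$, and $1/r_n\to1/f$ in measure. We have $1/r_n\in K_{n-j}$ and
$$M_n^j\Bigl(\frac1f-\frac1{r_n}\Bigr)=M_n^j(r_n-f)\cdot\frac1f\cdot\frac1{r_n}\to0\quad\text{in measure}.$$
Thus $\delta_{n,j}(1/f)\to0$ for every $j$, which means that $1/f\in X$.

\medskip
\emph{Proof of Claim \ref{deriv}.} Let $j\geq2$ and $r\in K\cap U_j$. Choose $r_n\in K_{n-j}$ with $\|M_n^j(r-r_n)\|_0<1/4$, taking $r_n=r$ for all large $n$. Since $r_{j-1}=0$, we have the finite sum
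$$r=\sum_{n\geq j-1}w_n,\qquad\text{where }w_n=r_{n+1}-r_n\in K_{n+2-j}\subseteq K_n.$$
Each of $|r-r_n|$ and $|r-r_{n+1}|$ is at most $1/(4M_n)$ outside a set of measure at most $1/4$. So $P(|w_n|\leq1/M_n)\geq1/2\geq2^{-n}$, and \eqref{small} yields
$$\|\partial_ir\|_0\leq\sum_{n\geq j-1}2^{-n}=2^{2-j}.$$
Hence $\partial_i:K\to L_0$ is continuous for the topology of $X$. As $K$ is dense in $X$ and $L_0$ is complete, it extends to $X$. The Leibniz rule passes to the extension by continuity.
\end{proof}

\subsection{Final remarks and problems}
Theorems \ref{thmB} and \ref{thmF} cannot be merged into one example, since a $B_0$-algebra that is a field is finite-dimensional by \cite{Ze1}. Nor can the algebra of Theorem \ref{thmB} carry a non-zero continuous submultiplicative seminorm: a maximal ideal of the associated unital Banach algebra would pull back to a proper closed ideal of finite codimension. Our proof passes from $p_j$ to $p_{j+2}$ in an essential way, and it says nothing about the closed ideal problem for commutative radical Banach algebras.

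Can a $B_0$-algebra without non-trivial closed ideals contain the Gurarij space? The proof of Theorem \ref{thmF} does not adapt directly, because we have no control over the derivatives of the polynomials $ks-1$ in Claim \ref{divide}.

Finally, Cameron and Vershik \cite{CV} showed that the Urysohn space is the completion of $\Int$ in a suitable invariant metric. Can the group in Theorem \ref{thmZ} be isometric to the Urysohn space?

\end{document}
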